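\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,framed}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\bn}{\bits^n}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}

\title{Agnostic Query Learning and Distance Estimation for\\ Juntas of Polynomial Threshold Functions}
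\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a Boolean function $g$ on $k$ bits, and let $\cC$ be the class of functions
\[
g(\sign(p_1(x)),\dots,\sign(p_k(x))),\qquad x\in\bn,
\]
where $p_1,\dots,p_k$ range over all degree-$d$ polynomials. We give two algorithms that query an \emph{arbitrary} function $f:\bn\to\bits$ and work under the uniform distribution. Put $M=(k/\eps)^{2^{O(d)}}$. The first algorithm finds a member of $\cC$ whose distance from $f$ is within $\eps$ of the minimum, using $\tilde O(n^d)\cdot M$ queries and time $\tilde O(n^{2d})\cdot 2^M$. In earlier algorithms with this error guarantee the exponent of $n$ grows with $1/\eps$, even for one halfspace. The second algorithm estimates the distance from $f$ to $\cC$ within $\pm\eps$ using $M$ non-adaptive queries. For fixed $d$ this is polynomial in $k/\eps$ and independent of $n$.

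We build on a principle that De, Diakonikolas and Servedio used for deterministic counting: after a bounded ``head'' has been fixed, a tuple of low-degree polynomials can be analyzed through second moments. Three ingredients let us apply it to polynomials that are not known in advance. One is a multidimensional central limit theorem which turns a ``local'' function into a true polynomial and preserves its correlation with $f$. Another is a sampling algorithm that optimizes over local functions. The last is a regularity lemma for $k$-tuples of polynomials whose head is a single set of polynomial size, in place of a decision tree.
\end{abstract}

\section{Introduction}

An agnostic learner must fit an arbitrary target function nearly as well as the best member of a given class. Distance estimation, which is equivalent to tolerant testing \cite{PRR06}, asks only how good that best fit is. In both problems the target may be far from the class, so the algorithm cannot assume that the target has any of the structure of the class.

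We study these problems for polynomial threshold functions (PTFs) under the uniform distribution on the cube. A degree-$d$ PTF is a function $\sign(p(x))$, where $p$ is a real polynomial of degree at most $d$ and $\sign(0)=1$. The case $d=1$ gives halfspaces.

Two basic questions have remained open. First, PTFs of constant degree can be learned agnostically in time $n^{\poly(1/\eps)}$. Can membership queries make the exponent independent of $\eps$? Second, can the distance to the class of degree-$d$ PTFs be estimated with a number of queries independent of $n$? We answer both affirmatively, for every $d$ and for every function of $k$ PTFs.

\subsection{Our main results.}

Given $g:\bits^k\to\bits$, let $\cC=\cC(n,d,g)$ consist of all functions $g(\sign(p_1),\dots,\sign(p_k))$ on $\bn$ with $\deg p_j\le d$. Write $\dist(f,\cC)=\min_{F\in\cC}\Pr_x[f(x)\ne F(x)]$. Both algorithms below receive $n$, $d$, the truth table of $g$, a parameter $0<\eps\le 1/2$, and query access to an arbitrary $f:\bn\to\bits$. In both statements $M=(k/\eps)^{2^{O(d)}}$.

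\begin{theorem}[Proper agnostic learning with queries]\label{thm:learn}
There is an algorithm that makes $\tilde O(n^d)\cdot M$ queries, runs in time $\tilde O(n^{2d})\cdot 2^M$, and outputs degree-$d$ polynomials $p_1,\dots,p_k$ which with probability at least $9/10$ satisfy
\[
\Pr_x\big[f(x)\ne g(\sign(p_1(x)),\dots,\sign(p_k(x)))\big]\le \dist(f,\cC)+\eps .
\]
\end{theorem}

\begin{theorem}[Distance estimation]\label{thm:estimate}
There is an algorithm that makes $M$ non-adaptive queries, runs in time $n\cdot 2^M$, and outputs a number which with probability at least $9/10$ is within $\pm\eps$ of $\dist(f,\cC)$.
\end{theorem}

For example, halfspaces and intersections of $k$ halfspaces over the cube can be learned agnostically and properly in time $\tilde O(n^2)\cdot 2^{\poly(k/\eps)}$. The distance to either class can be estimated with $\poly(k/\eps)$ queries.

\smallskip
\noindent{\bf Previous work.}
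Kalai, Klivans, Mansour and Servedio \cite{KKMS08} learn halfspaces agnostically by polynomial regression, in time $n^{\poly(1/\eps)}$. Their method is improper. It extends to $\cC$ through noise sensitivity bounds for PTFs \cite{DRST14,HKM14}. The recent proof of the asymptotic Gotsman--Linial conjecture \cite{Ope26} improves the dependence on $d$, but the exponent of $n$ still grows with $1/\eps$. For learning from random examples there is evidence that this growth is necessary \cite{KKMS08,DFT15}. The $\poly(n^d)$-time algorithms of \cite{DKS18,DK19} tolerate a small amount of noise, but do not reach the optimal error plus $\eps$.

Queries are known to help for decision trees \cite{GKK08}, through sparsity of the Fourier spectrum. Majority has no such sparsity. The result closest to Theorem~\ref{thm:learn} is due to Diakonikolas, Kane, Kontonis, Tzamos and Zarifis \cite{DKK24}. They obtain fixed polynomial time with queries in \emph{Gaussian} space, for functions of a few linear forms. Their dimension reduction relies on rotation invariance, which the cube lacks. Moreover, a degree-$2$ PTF such as $\sign(\sum_i x_{2i-1}x_{2i})$ does not depend on few linear forms.

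On the testing side, Matulef, O'Donnell, Rubinfeld and Servedio \cite{MORS10} test halfspaces with $\poly(1/\eps)$ queries. Tolerant testing can be much harder than ordinary testing \cite{FF06}. The result closest to Theorem~\ref{thm:estimate} is due to De, Mossel and Neeman \cite{DMN21}, and it also concerns functions of a few linear forms in Gaussian space. For intersections of $k$ halfspaces it uses $k^{\poly(\log k/\eps)}$ queries. Blais, Ferreira Pinto and Harms \cite{BFH21} noted the lack of testing bounds for PTFs of degree above one. We know of no earlier dimension-independent distance estimator for such PTFs, nor for intersections of halfspaces over the cube.

\subsection{Techniques.}

Our starting point is the work of De, Diakonikolas and Servedio \cite{DDS14} on deterministic approximate counting for juntas of degree-$2$ PTFs. They fix a bounded head, common to all $k$ polynomials, so that the remaining tails are regular. A multidimensional central limit theorem (CLT) then reduces the tails to means and covariances. This replaces a running time of $n^{\poly(1/\eps)}$ by a fixed polynomial. We use the same principle to \emph{construct} polynomials: if only second moments matter, a regular tail may be replaced by any other with the same second moments.

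\paragraph{Step (i): Relaxing polynomials to local strategies.}
As in junta testing \cite{FKRSS04}, hash the coordinates into a bounded number $r$ of buckets. Write $x_i=y_{h(i)}z_i$, with one sign $y_b$ per bucket. Up to a small error, a polynomial in $x$ becomes a polynomial in $y$ in which the coefficient of $\prod_{b\in A}y_b$ depends only on the part of $z$ in the buckets of $A$. We relax the problem by allowing these coefficients to be \emph{arbitrary} functions of those parts of $z$, with values in a finite grid. We call such a family of functions a local strategy.

\paragraph{Step (ii): Returning to polynomials.}
In each bucket, we keep the part of the strategy that is linear in $x$ and evaluate the rest on an independent dummy input. Once the dummies are fixed, this is a true degree-$d$ polynomial. The operation preserves the relevant second moments, and a slightly smoothed $f$ is nearly linear in each bucket. Our CLT concludes that correlation with $f$ is preserved. Its proof uses Lindeberg's method, as in the invariance principles of \cite{MOO10,Mos10}.

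\paragraph{Step (iii): Optimizing over local strategies.}
When each function sees one bucket, this is a dense constraint satisfaction problem, which can be solved by exhaustive sampling \cite{GGR98,AKK99}. When functions see $d$ buckets, we apply exhaustive sampling recursively. Each application lowers $d$ by one and increases the length of a symbol polynomially. Optimization problems of this higher arity also arise in nondeterministic property testing \cite{LV13,KM15}.

\paragraph{Step (iv): The regularity lemma.}
Different restrictions of the head may leave polynomials of very different magnitudes, and all of them must fit together into one degree-$d$ polynomial. We therefore need one fixed set of head variables. Collecting all the variables in the decision tree of \cite{DDS14} would cost an exponential factor. We show that a set of polynomial size suffices.

\subsection{Organization.}
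Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:clt} proves the CLT. Section~\ref{sec:transform} passes between polynomials and local strategies, and Section~\ref{sec:solve} shows how to find a good strategy. The two main theorems are deduced in Section~\ref{sec:main}. The regularity lemma is proved last, in Section~\ref{sec:reg}.

\section{Definitions, Notation and Useful Background}\label{sec:prelim}

\paragraph{Conventions.}
Polynomials on the cube are multilinear. We write $\chi_S(x)=\prod_{i\in S}x_i$, $\|p\|_q=\E[|p|^q]^{1/q}$, and $\Inf_i(p)=\sum_{S\ni i}\widehat p(S)^2$. If $\deg p\le d$ then $\sum_i\Inf_i(p)\le d\|p\|_2^2$. The Euclidean norm is $|\cdot|$, and $x\circ x'$ is the coordinatewise product. We work with
\[
\cor(f)=\max_{F\in\cC}\E[fF]=1-2\,\dist(f,\cC).
\]
Constants hidden by $O(\cdot)$ are absolute. We prove error bounds of $O(\eps)$ and rescale $\eps$ at the end. A quantity is \emph{moderate} if it is at most $(k/\eps)^{2^{O(d)}}$.

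\paragraph{Moments, anti-concentration and noise sensitivity.}

\begin{fact}[Hypercontractivity; see \cite{OD14}]\label{fact:hyp}
If $\deg p\le d$ and $q\ge2$ then $\|p\|_q\le(q-1)^{d/2}\|p\|_2$. This also holds when the coefficients of $p$ lie in a Euclidean space. For every subset $E$ of the cube, $\sum_S2^{-|S|}\widehat{\mathbf 1_E}(S)^2\le\Pr[E]^{4/3}$.
\end{fact}

\begin{fact}[\cite{CW01,MOO10}]\label{fact:anti}
If $\deg p\le d$, $\|p\|_2=1$ and $\alpha>0$, then
\[
\Pr[|p(x)|\le2\alpha]\le O(d\alpha^{1/d})+O(9^d\alpha^{-4})\textstyle\sum_i\Inf_i(p)^2 .
\]
\end{fact}

To obtain this form, apply the basic invariance principle \cite[Chapter 11]{OD14} to a smooth function that equals $1$ on $[-2\alpha,2\alpha]$ and vanishes outside $[-3\alpha,3\alpha]$. Then apply the Carbery--Wright inequality.

\begin{fact}[\cite{HKM14}]\label{fact:ns}
Let $e\in\bn$ have independent coordinates, each equal to $-1$ with probability $\delta$. If $\deg p\le d$ then $\Pr[\sign(p(x))\ne\sign(p(x\circ e))]\le2^{O(d)}\delta^{1/(4d+6)}$.
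\end{fact}

\paragraph{Smoothing the target.}
Fix $\delta\le1/4$, with $1/\delta$ moderate, for which the bound in Fact~\ref{fact:ns} is at most $\eps/(2k)$. Let $f_\delta(x)=\E_e[f(x\circ e)]$. Then
\begin{equation}\label{eq:smooth}
|\E[f_\delta F]-\E[fF]|\le\eps\quad\text{for all }F\in\cC .
\end{equation}
Since $\widehat{f_\delta}(S)=(1-2\delta)^{|S|}\widehat f(S)$, we also have
\begin{equation}\label{eq:decay}
\textstyle\sum_S|S|\,\widehat{f_\delta}(S)^2\le1/\delta,\qquad \sum_S|S|^2\,\widehat{f_\delta}(S)^2\le1/\delta^2 .
\end{equation}

\paragraph{Smoothing the hypothesis.}
Let $\alpha=(\eps/(2kd))^d$. Take a smooth $\sigma:\R\to[-1,1]$ that equals $\sign$ outside $(-\alpha,\alpha)$. Take a smooth $\sigma_0:\R\to[0,1]$ that equals $1$ on $[-\alpha,\alpha]$ and $0$ outside $[-2\alpha,2\alpha]$. Extend $g$ multilinearly to $[-1,1]^k$, and for $v\in\R^k$ put
\[
\varphi(v)=g(\sigma(v_1),\dots,\sigma(v_k)),\qquad\psi(v)=2\textstyle\sum_j\sigma_0(v_j),\qquad\Theta(t,v)=t\varphi(v)-\psi(v).
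\]
We can choose $\sigma,\sigma_0$ so that the first three derivatives of $\varphi$ and $\psi$ have operator norm at most a moderate number $\beta\ge1$. For $|t|\le1$,
\begin{equation}\label{eq:sandwich}
t\,g(\sign(v))-4\textstyle\sum_j\mathbf 1[|v_j|\le2\alpha]\ \le\ \Theta(t,v)\ \le\ t\,g(\sign(v)).
\end{equation}

\paragraph{Buckets.}
A map $h:[n]\to[r]$ defines buckets $B_b=h^{-1}(b)$. We write $z[b]$ for the coordinates of $z$ in $B_b$, and $z[A]$ for those in the buckets of $A\subseteq[r]$. We write $S\to A$ if $h$ maps $S$ bijectively onto $A$. Let $\cA=\{A\subseteq[r]:|A|\le d\}$ and $R=|\cA|$. For independent uniform $y\in\bits^r$ and $z\in\bn$ we always set
\[
x_i=y_{h(i)}z_i .
\]
Then $x$ is uniform and independent of $y$. Two quantities measure collisions:
\[
\kappa_1=\sum_b\ \sum_{S:|S\cap B_b|\ge2}\widehat{f_\delta}(S)^2,\qquad
\kappa_2=\sum_b\ \sum_{i\ne i'\in B_b}\Inf_i(f_\delta)\,\Inf_{i'}(f_\delta).
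\]
By \eqref{eq:decay}, each has expectation at most $1/(\delta^2r)$ for a uniformly random $h$.

\section{A multidimensional CLT for local polynomials}\label{sec:clt}

This section shows that a regular local function can be turned into a polynomial in $x$ with little change in its joint behavior with $f_\delta$. Fix $h$ and a set $J\subseteq[r]$ of head buckets. Let $\zeta_b=(y_b,z[b])$. A \emph{local polynomial} is an expression
\[
P=\sum_{A\in\cA,\ A\cap J=\emptyset}\chi_A(y)\,C_A ,
\]
where $C_A$ is an $\R^k$-valued function of $z[A]$ and $(\zeta_b)_{b\in J}$. Put
\[
I_b=\sum_{A\ni b}|C_A|^2,\qquad \cI=\E\sum_bI_b,\qquad\Lambda=\E\sum_bI_b^2 .
\]

Let $(y',z')$ be an independent copy of $(y,z)$, with corresponding $x'$ and $\zeta'_b$. For a function $G$ of $\zeta_b$, let $\Pi_bG=\sum_{i\in B_b}\E[Gx_i]\,x_i$ be its projection onto the linear forms in $x[b]$. Define
\[
\cS_bG=(\Pi_bG)(\zeta_b)+(G-\Pi_bG)(\zeta'_b).
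\]
The two summands are independent and the first has mean zero, so $\cS_b$ is an $L^2$ isometry. It fixes constants and preserves $\E[Gx_i]$ for $i\in B_b$. On functions of several buckets, $\cS_b$ acts with the other buckets held fixed. The \emph{decoupling} $P^{\dec}$ is the result of applying $\cS_b$ for every $b\notin J$.

Since $\cS_bG=G(\zeta_b')+\sum_{i\in B_b}\E[Gx_i](x_i-x'_i)$, decoupling turns a term $\chi_A(y)C(z[A])$ into
\begin{equation}\label{eq:explicit}
\sum_{A_1\subseteq A}\chi_{A\setminus A_1}(y')\sum_{S\to A_1}\E_z\Big[C\big(z[A_1],z'[A\setminus A_1]\big)\chi_S(z)\Big]\prod_{i\in S}(x_i-x_i').
\end{equation}
For fixed $(y',z')$ this is a polynomial in $x$ of degree at most $|A|$.

\begin{theorem}\label{thm:clt}
Every local polynomial $P$ satisfies
\[
\big|\E\Theta(f_\delta(x),P)-\E\Theta(f_\delta(x),P^{\dec})\big|\le2^{O(d)}\beta\Big(\sqrt{\cI\Lambda}+\sqrt{\Lambda/\delta}+\sqrt{\kappa_1\cI}\Big).
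\]
\end{theorem}

\subsection{Moments of partially decoupled polynomials.}

\begin{lemma}\label{lem:moments}
For $A\in\cA$, let $G_A$ be an $\R^k$-valued function of $(\zeta_b)_{b\in A}$ that is odd in $y_b$ for each $b\in A$. Let $V\subseteq[r]$, and obtain $G'_A$ from $G_A$ by applying $\cS_b$ for all $b\in V$. Then
\[
\E\Big|\sum_AG'_A\Big|^2=\E\sum_A|G_A|^2,\qquad
\E\Big|\sum_AG'_A\Big|^4\le2^{O(d)}\,\E\Big(\sum_A|G_A|^2\Big)^2 .
\]
\end{lemma}

\begin{proof}
Negating both $y_b$ and $y_b'$ preserves the distribution, and it negates $G'_A$ exactly when $b\in A$. Thus the $G'_A$ are orthogonal, and the first assertion follows from the isometry property. The same symmetry lets us multiply each $G_A'$ by $\chi_A(s)$, for an independent uniform $s\in\bits^r$. Applying Fact~\ref{fact:hyp} to $s$ bounds the fourth moment by $9^d\sum_{A,A'}\E[|G'_A|^2|G'_{A'}|^2]$.

For $Y\subseteq[r]$, let $\E_Y$ denote conditional expectation given $(\zeta_b,\zeta_b')_{b\in Y}$. If $Y=A\cap A'$, then $G'_A$ and $G'_{A'}$ are independent under this conditioning. Hence
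\[
\sum_{A,A'}\E\big[|G'_A|^2|G'_{A'}|^2\big]\le\sum_{Y\in\cA}\E\Big(\sum_{A\supseteq Y}\E_Y|G'_A|^2\Big)^2 .
\]
View $(G_A)_{A\supseteq Y}$ as a function $U_Y$ of the buckets in $Y$, with values in the direct sum of the $L^2$ spaces of the remaining buckets. The operators $\cS_b$ with $b\notin Y$ are isometries of these spaces. So the term indexed by $Y$ equals $\|(\prod_{b\in Y\cap V}\cS_b)U_Y\|_4^4$.

For a vector-valued function $U$ of $\zeta_b$, Fact~\ref{fact:hyp} and Bessel's inequality give $\|\Pi_bU\|_4\le\sqrt3\|U\|_2\le\sqrt3\|U\|_4$. Thus $\cS_b$ has norm at most $1+2\sqrt3<5$ on $L^4$. By Jensen's inequality, the term indexed by $Y$ is therefore at most
\[
5^{4d}\|U_Y\|_4^4\le5^{4d}\,\E\Big(\sum_{A\supseteq Y}|G_A|^2\Big)^2 .
\]
When we sum over $Y$, each product $|G_A|^2|G_{A'}|^2$ appears at most $2^d$ times.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:clt}.}

Apply the operators $\cS_b$ one at a time. Just before and just after step $b$, the polynomial equals $P_0+\Delta$ and $P_0+\Delta'$ respectively. Here $\Delta$ collects the terms with $A\ni b$, $\Delta'=\cS_b\Delta$, and $P_0$ does not involve bucket $b$. Write $f_\delta=f_0+f_1+f_2$, splitting the Fourier expansion according to whether $|S\cap B_b|$ is $0$, $1$, or at least $2$. Note that $|f_0|\le1$.

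Let $\E'$ denote expectation over $\zeta_b,\zeta_b'$ alone. Then
\[
\E'\Delta=\E'\Delta'=0,\quad\ \E'[\Delta\Delta^T]=\E'[\Delta'\Delta'^T],\quad\ \E'[f_1\Delta]=\E'[f_1\Delta'],\quad\ \E'[f_2\Delta']=0 .
\]
We have $\Theta(f_\delta,v)=\Theta(f_0,v)+(f_1+f_2)\varphi(v)$. Expand the first summand around $v=P_0$ to second order, and the second summand to first order. By the identities above, the Taylor terms before and after the step have equal expectations, except for the term containing $f_2\Delta$. So the step changes the expectation of $\Theta$ by at most
\[
\beta\,\E\Big[|\Delta|^3+|\Delta'|^3+|f_1+f_2|\big(|\Delta|^2+|\Delta'|^2\big)+|f_2|\,|\Delta|\Big].
\]

Apply Lemma~\ref{lem:moments} to the terms with $A\ni b$, with the head buckets fixed, and then average over the head. Both $\Delta$ and $\Delta'$ have second moment $\E I_b$ and fourth moment at most $2^{O(d)}\E I_b^2$. By Cauchy--Schwarz, the change is at most
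\[
2^{O(d)}\beta\Big(\sqrt{\E I_b\cdot\E I_b^2}+\|f_1+f_2\|_2\sqrt{\E I_b^2}+\|f_2\|_2\sqrt{\E I_b}\Big).
\]
Summed over $b$, the quantities $\|f_1+f_2\|_2^2$ total at most $1/\delta$ by \eqref{eq:decay}, and the quantities $\|f_2\|_2^2$ total at most $\kappa_1$. Another application of Cauchy--Schwarz finishes the proof. \qed

\section{Transforming a $k$-tuple of polynomials into a local strategy}\label{sec:transform}

We now express $\cor(f)$, up to $O(\eps)$, as the value of a game of the following kind.

\begin{definition}
A \emph{$d$-local game} consists of a product $\Omega=\Omega_0\times\Omega_1\times\dots\times\Omega_r$ of finite probability spaces, a finite alphabet $\Sigma$, and a payoff $u:\Omega\times\Sigma^{\cA}\to\R$. A \emph{strategy} is a family $c=(c_A)_{A\in\cA}$ of functions $c_A:\prod_{b\in A}\Omega_b\to\Sigma$. Its value is $\val(c)=\E_\omega\,u(\omega,(c_A(\omega_A))_A)$.
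\end{definition}

In particular $c_\emptyset$ is a constant, and no $c_A$ sees the coordinate $\omega_0$.

\begin{theorem}\label{thm:transform}
For uniformly random $h:[n]\to[r]$, the game of Section~\ref{sec:game} has both of the following properties with probability at least $0.95$.
\begin{enumerate}
\item[(i)] Some strategy has value at least $\cor(f)-O(\eps)$.
\item[(ii)] For every strategy $c$, the procedure {\bf Extract} of Section~\ref{sec:extract} outputs a random $F\in\cC$ with $\E_F\E_x[fF]\ge\val(c)-O(\eps)$. In particular $\val(c)\le\cor(f)+O(\eps)$.
\end{enumerate}
\end{theorem}

Part (i) rests on the next lemma, which is proved in Section~\ref{sec:reg}. For $\rho\in\bits^H$, we write $p_\rho$ for the restriction of $p$ to $x_H=\rho$.

\begin{lemma}[Non-adaptive regularity lemma]\label{lem:reg}
Let $p_1,\dots,p_k$ be degree-$d$ polynomials with no zeros on $\bn$, and let $0<\eta\le1/2$. There is a set $H\subseteq[n]$ of size at most $k(2d/\eta)^{O(d)}$ such that for every $j$,
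\[
\Pr_{\rho\in\bits^H}\Big[\max_i\Inf_i(p_{j,\rho})>\eta\|p_{j,\rho}\|_2^2\Big]\le\eta .
\]
\end{lemma}

\subsection{Setup for the game.}\label{sec:game}

Let $C$ be a sufficiently large absolute constant. Put
\[
\tau=\frac{2^{-Cd}\eps^2\delta\alpha^4}{kd\beta^2},
\]
and let the integer $D\ge1$ be the size bound of Lemma~\ref{lem:reg} for $\eta=\tau/(2k^3d^2)$. Then set
\[
N=(d+1)(D+1)^d,\qquad r=\lceil(D/\tau)^C\rceil,\qquad K=\lceil(RN/\tau)^C\rceil .
\]
All of $1/\tau,D,N,r,R,K$ are moderate. Note that $1/\tau$ exceeds each of $k,2^d,\beta,1/\delta$ and $1/\eps$.

A \emph{template} consists of a set $J\subseteq[r]$ with $|J|\le D$ and polynomials $a_{j,l}$ on $\bits^J$, for $j\in[k]$ and $l\in[N]$. These have degree at most $d$ and integer coefficients of magnitude at most $(N^2(2K+1))^{N^2}$. We require the vector $a_j(\rho)=(a_{j,l}(\rho))_l$ to be nonzero for all $j$ and $\rho$, and we put $\lambda_j(\rho)=a_j(\rho)/|a_j(\rho)|$.

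A symbol of $\Sigma$ consists of a template, a sign, and a $k\times N$ table with entries in the grid $\Gamma=\{m/K:m\in\mathbb Z,\ |m|\le K^2\}$. Thus $\log|\Sigma|$ is moderate. Given $\gamma\in\Sigma^\cA$, we read
\begin{itemize}
\item the template from $\gamma_\emptyset$;
\item a sign $s_b$ from $\gamma_{\{b\}}$, for each $b\in J$;
\item numbers $t_{A,j,l}$ from the table in $\gamma_A$, with the rule that $t_{A,j,l}$ is read as $0$ unless $A\cap J=\emptyset$ and $|A|+\deg a_{j,l}\le d$.
\end{itemize}
The coordinates of $\omega$ are $\omega_0=(y,e)$, with $e$ as in Fact~\ref{fact:ns}, and $\omega_b=z[b]$ for $b\in[r]$. Define
\[
\rho=(y_bs_b)_{b\in J},\qquad C_{A,j}=\sum_l\lambda_{j,l}(\rho)\,t_{A,j,l},\qquad P=\sum_A\chi_A(y)C_A,\qquad I_b=\sum_{A\ni b}|C_A|^2,
\]
where $C_A=(C_{A,j})_{j\in[k]}$. The payoff is
\[
u(\omega,\gamma)=\Theta\big(f(x\circ e),P\big)-\eps\sum_b\Big(\frac{I_b}{kd}+\frac{I_b^2}{9^d\tau}\Big).
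\]
Its magnitude is moderate, and \emph{one query to $f$ determines the whole function $u(\omega,\cdot)$}. Under any strategy $c$, the expression $P$ is a local polynomial in the sense of Section~\ref{sec:clt}. Since $\Theta$ is affine in its first argument,
\begin{equation}\label{eq:val}
\val(c)=\E\Theta(f_\delta(x),P)-\eps\Big(\frac{\cI}{kd}+\frac{\Lambda}{9^d\tau}\Big).
\end{equation}

\subsection{From polynomials to a strategy.}

We show that part (i) of Theorem~\ref{thm:transform} holds with probability at least $0.97$.

Let $p_1,\dots,p_k$ attain $\cor(f)$. After adding a tiny positive constant, we may assume that they have no zeros on the cube. Take $H$ from Lemma~\ref{lem:reg}, so that $|H|\le D$. Put $\bar p_{j,\rho}=p_{j,\rho}/\|p_{j,\rho}\|_2$ and $w_i(\rho)=\sum_j\Inf_i(\bar p_{j,\rho})$. We always have $\sum_iw_i\le kd$. Except with probability $k\eta$, every $w_i$ is at most $k\eta$. Hence
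\begin{equation}\label{eq:w}
\E_\rho\textstyle\sum_iw_i(\rho)^2\le k^2d\eta+k^3d^2\eta\le\tau .
\end{equation}
Let $\bar P(x)=(\bar p_{j,x_H}(x))_{j\in[k]}$. By \eqref{eq:smooth}, \eqref{eq:sandwich}, \eqref{eq:w} and Fact~\ref{fact:anti},
\begin{equation}\label{eq:barP}
\E\Theta(f_\delta,\bar P)\ge\cor(f)-\eps-O(kd\alpha^{1/d})-O(9^d\alpha^{-4}\tau)\ge\cor(f)-O(\eps).
\end{equation}

\paragraph{The template.}
Fix $j$ and $0\le m\le d$. The homogeneous degree-$m$ part of $p_{j,\rho}$ depends on $\rho$ as a polynomial of degree at most $d-m$. As $\rho$ varies, these parts therefore span a space of dimension at most $(D+1)^d$. Choose an orthonormal basis of this space for each $m$, and pad the union of the bases with zeros to obtain $q_{j,1},\dots,q_{j,N}$. Let $m_{j,l}$ be the degree of $q_{j,l}$, taken to be $0$ for padding, and put $a^*_{j,l}(\rho)=\E[p_{j,\rho}\,q_{j,l}]$. Then $\deg a^*_{j,l}\le d-m_{j,l}$, and
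\[
\bar p_{j,\rho}=\sum_l\lambda^*_{j,l}(\rho)\,q_{j,l},\qquad\text{where }\lambda_j^*(\rho)=a_j^*(\rho)/|a_j^*(\rho)| .
\]
The vectors $a^*_j(\rho)$ may have very different lengths, but only their directions matter. The next claim uses the classical argument for bounding the weights of a halfspace \cite{MTT61}.

\begin{claim}\label{clm:int}
There are polynomials $a_{j,l}$ on $\bits^H$ of degree at most $d-m_{j,l}$, with coefficients as allowed in a template, such that $a_j(\rho)\ne0$ and $|\lambda_j(\rho)-\lambda^*_j(\rho)|\le2\sqrt N/K$ for all $j,\rho$.
\end{claim}

\begin{proof}
Drop the index $j$. For each $\rho$, let $\ell$ maximize $|a^*_\ell(\rho)|$, let $s=\sign(a^*_\ell(\rho))$, and let $n_l=\lfloor Ka^*_l(\rho)/|a^*_\ell(\rho)|\rfloor$. Impose the constraints
\[
s\,a_\ell(\rho)\ge1,\qquad n_l\,s\,a_\ell(\rho)\le Ka_l(\rho)\le(n_l+1)\,s\,a_\ell(\rho)\quad(l\in[N]).
\]
Taken over all $\rho$, these form a linear system in the at most $N^2$ coefficients of the $a_l$. Its entries are integers of magnitude at most $2K+1$, and a large multiple of $a^*$ satisfies it. By Cramer's rule it has a rational solution whose numerators and common positive denominator are at most $(N^2(2K+1))^{N^2}$ in magnitude. Clearing the denominator preserves the constraints.

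For this integer solution, $a(\rho)/|a_\ell(\rho)|$ and $a^*(\rho)/|a^*_\ell(\rho)|$ differ by at most $1/K$ in each coordinate. Both have length at least $1$, so their normalizations differ by at most $2\sqrt N/K$.
\end{proof}

\paragraph{The hash function.}
Put $J=h(H)$. Call a set $S\subseteq[n]\setminus H$ of size at most $d$ \emph{bad} if $h$ is not injective on $S$ or $h(S)$ meets $J$. This has probability at most $(d^2+dD)/r$. Define
\[
X_1=\E_\rho\sum_j\sum_{S\text{ bad}}\widehat{\bar p_{j,\rho}}(S)^2,\qquad X_2=\E_\rho\sum_b\Big(\sum_{i\in B_b\setminus H}w_i(\rho)\Big)^2 .
\]
Then $\E_hX_1\le k(d^2+dD)/r$, and $\E_hX_2\le\tau+(kd)^2/r\le2\tau$. By Markov's inequality and the choice of $r$, the following hold together with probability at least $0.97$: $h$ is injective on $H$, $X_1\le(\eps/\beta)^2$, and $X_2\le200\tau$. Fix such an $h$, and identify $H$ with $J$.

\paragraph{The strategy.}
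Use the template of Claim~\ref{clm:int}. For $i\in H$ let $s_{h(i)}=z_i$, so that $\rho=x_H$. For $A\cap J=\emptyset$, let $t_{A,j,l}$ be the point of $\Gamma$ nearest to
\[
t^*_{A,j,l}(z[A])=\sum_{S\to A}\widehat{q_{j,l}}(S)\chi_S(z).
\]
This vanishes unless $|A|=m_{j,l}$, so the reading rule discards nothing. We have $\|t^*\|_2\le1$ and $|t-t^*|\le(1+(t^*)^2)/K$. Fact~\ref{fact:hyp} then gives $\|t-t^*\|_4\le(1+7^d)/K$. Let
\[
C^*_{A,j}=\sum_l\lambda^*_{j,l}(\rho)\,t^*_{A,j,l}=\sum_{S\to A}\widehat{\bar p_{j,\rho}}(S)\chi_S(z).
\]
For each fixed $\rho$, the rounding bound and Claim~\ref{clm:int} give
\[
\|C_{A,j}-C^*_{A,j}\|_4\le\xi:=4N7^d/K .
\]

Now $P^*=\sum_A\chi_A(y)C^*_A$ is exactly $\bar P$ with its bad monomials deleted. Hence $\E|P-\bar P|\le\sqrt{X_1}+kR\xi\le2\eps/\beta$. Since $\Theta(f_\delta,\cdot)$ is $2\beta$-Lipschitz, \eqref{eq:barP} yields $\E\Theta(f_\delta,P)\ge\cor(f)-O(\eps)$.

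It remains to bound the two penalties in \eqref{eq:val}. Since $\E\sum_A|C^*_A|^2\le k$, we have $\cI\le2kd+2kdR\xi^2\le4kd$. For fixed $\rho$, Fact~\ref{fact:hyp} gives
\[
\|I_b\|_2\le\sum_j\sum_{A\ni b}\|C_{A,j}\|_4^2\le2\cdot3^d\sum_{i\in B_b\setminus H}w_i(\rho)+2kR\xi^2 .
\]
Therefore $\Lambda\le8\cdot9^dX_2+8r(kR\xi^2)^2=O(9^d\tau)$. Both penalties are $O(\eps)$, which proves part (i). \qed

\subsection{The {\bf Extract} procedure.}\label{sec:extract}

Call $i_b\in B_b$ a \emph{representative} of its bucket if $\Inf_{i_b}(f_\delta)\ge\max_{i\in B_b}\Inf_i(f_\delta)-\eps^2/D$. Empty buckets need no representative. Let $T=\lceil(kNR2^dK\beta/\eps)^2(4n)^d\rceil$, which is $n^d$ times a moderate factor.

\begin{framed}
\noindent{\bf Extract}

\smallskip
\noindent{\bf Input:} a strategy $c$, and representatives $i_b$.

\noindent{\bf Output:} degree-$d$ polynomials $p_1,\dots,p_k$, which define $F\in\cC$.
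\begin{enumerate}
\item Read the template from $c_\emptyset$. Draw $(y',z')$ uniformly, and form $x'$.
\item For each $j,l$, compute the decoupling of $\sum_A\chi_A(y)\,t_{A,j,l}(z[A])$ by formula \eqref{eq:explicit}, replacing the expectations by averages over $T$ fresh samples of $z$. Call the result $Q_{j,l}(x)$.
\item For $b\in J$, let $\tilde x[b]$ be $x'[b]$ with coordinate $i_b$ replaced by the variable $x_{i_b}$. Put $\tilde\rho_b(x)=y'_b\,s_b(y_b'\,\tilde x[b])$.
\item Output $p_j(x)=\sum_la_{j,l}(\tilde\rho(x))\,Q_{j,l}(x)$ for $j\in[k]$.
\end{enumerate}
\end{framed}

Each $\tilde\rho_b$ depends on at most one bit of $x$, so it is affine. The reading rule gives $\deg Q_{j,l}\le d-\deg a_{j,l}$. Thus $\deg p_j\le d$. The procedure evaluates $c$ at no more than $RT+2D$ points: one for each set $A_1$ and each sample, and two for each head bucket.

\begin{proof}[Proof of Theorem~\ref{thm:transform}(ii)]
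With probability at least $0.98$ we have $\kappa_1,\kappa_2\le100/(\delta^2r)$. Fix such an $h$ and any strategy $c$.

\emph{Decoupling the tail.} Put $X=\cI/(kd)$ and $Y=\Lambda/(9^d\tau)$. By the choice of $\tau$ and $r$, the bound in Theorem~\ref{thm:clt} is at most
\[
\eps\big(\sqrt{XY}+\sqrt Y+\sqrt X\big)\le\eps(X+Y+1).
\]
So \eqref{eq:val} gives $\E\Theta(f_\delta,P^{\dec})\ge\val(c)-\eps$.

\emph{Estimating the coefficients.} Let $\tilde P_j=\sum_l\lambda_{j,l}(\rho)Q_{j,l}(x)$, with the original $\rho$. If Step 2 used exact expectations, $\tilde P$ would equal $P^{\dec}$. Fix $x,y',z'$. The contribution of a pair $(A,A_1)$ to $Q_{j,l}(x)$ is, up to sign, an average of $T$ independent copies of
\[
t_{A,j,l}\cdot\sum_{S\to A_1}\chi_S(z)\prod_{i\in S}(x_i-x_i').
\]
This variable has second moment at most $K^2(4n)^d$. There are at most $R2^d$ pairs, so $\E|\tilde P-P^{\dec}|\le kNR2^dK\sqrt{(4n)^d/T}\le\eps/\beta$. Put $\Psi=g(\sign(\tilde P))$. The Lipschitz bound and \eqref{eq:sandwich} give $\E[f_\delta\Psi]\ge\val(c)-3\eps$.

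\emph{Decoupling the head.} Let $W=\bigcup_{b\in J}(B_b\setminus\{i_b\})$. In any one bucket, let $s$ be the sum of the influences of $f_\delta$ and let $m$ be their maximum. Then
\[
(s-m)^2\le s(s-m)\le\sum_{i\ne i'\in B_b}\Inf_i(f_\delta)\Inf_{i'}(f_\delta)\le\kappa_2 .
\]
Consequently $\sum_{i\in W}\Inf_i(f_\delta)\le D(\sqrt{\kappa_2}+\eps^2/D)\le2\eps^2$. Let $\mathcal M$ be the operator that averages over $x_W$. Then $\|f_\delta-\mathcal Mf_\delta\|_2\le2\eps$.

View $\Psi$ as a function of $x$, of $y_J$, and of independent randomness, using $\rho_b=y_bs_b(y_bx[b])$. We obtain
\[
\E[f_\delta\cdot\mathcal M\Psi]=\E[\mathcal Mf_\delta\cdot\Psi]\ge\val(c)-5\eps .
\]
The variables $y'_J$ and $x'_W$ are uniform and independent of everything on which $\Psi$ depends. Substituting them for $y_J$ and $x_W$ turns $\rho$ into $\tilde\rho$. It also turns $\Psi$ into the output $F$, because $p_j$ is then a positive multiple of $\tilde P_j$. So the left side above equals $\E_F\E_x[f_\delta F]$, and \eqref{eq:smooth} completes the proof.
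\end{proof}

\section{Finding a near-optimal local strategy}\label{sec:solve}

The result of this section holds for every $d$-local game.

\begin{lemma}\label{lem:list}
Consider a $d$-local game with $|u|\le U$, where $U\ge1$ and $|\Sigma|\ge2$. There is $M_0=(2RU\log|\Sigma|/\eps)^{2^{O(d)}}$ and a randomized construction of a list of at most $2^{M_0}$ strategies with the following properties.
\begin{enumerate}
\item[(a)] With probability at least $0.99$, some strategy on the list has value within $\eps$ of the maximum.
\item[(b)] For each $\omega$ there are at most $M_0$ points $\omega^\circ$ such that the functions $u(\omega^\circ,\cdot)$ determine the symbols and payoffs at $\omega$ of all strategies on the list. These points depend only on $\omega$ and the random choices. The symbols and payoffs can be computed with $2^{M_0}$ evaluations of $u$ and operations on points.
\end{enumerate}
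\end{lemma}

\begin{proof}
Put $\eps'=\eps/(100d)$. For $1\le m\le d$ we reduce an $m$-local game $(\Sigma,u)$ to a random $(m-1)$-local game $(\Sigma',u')$ on the same space. Let $t=\lceil8R^2U^2\ln(2|\Sigma|)/\eps'^2\rceil$. For every $A$ of size $m$ and every $s\in[t]$, draw an independent random point of $\Omega$. Let $\omega^{A,s}$ be the result of overwriting its coordinates in $A$ by those of $\omega$.

\emph{The new game.} A symbol of $\Sigma'$ consists of a symbol of $\Sigma$ and a table of symbols of $\Sigma$. The table is indexed by triples $(A,s,A')$ with $|A|=m$, $s\in[t]$, $|A'|\le m$ and $A'\ne A$. For such a triple, $|A\cap A'|\le m-1$. Given $\omega$ and a move $\gamma'$ of the new game, we \emph{decode} a move $\gamma$ of the old game as follows.
\begin{itemize}
\item If $|A|<m$, then $\gamma_A$ is the first component of $\gamma'_A$.
\item If $|A|=m$, then $\gamma_A$ is the first symbol $\sigma\in\Sigma$ that maximizes $\sum_su(\omega^{A,s},\gamma^{s,\sigma})$. Here $\gamma^{s,\sigma}_A=\sigma$, and for $A'\ne A$ the symbol $\gamma^{s,\sigma}_{A'}$ is entry $(A,s,A')$ of the table in $\gamma'_{A\cap A'}$.
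\end{itemize}
Set $u'(\omega,\gamma')=u(\omega,\gamma)$. If $\gamma'$ comes from an $(m-1)$-local strategy, then $\gamma_A$ depends only on $\omega_A$. So every strategy of the new game decodes to a strategy of the old game with the same value.

\emph{The loss in value.} Start with an optimal strategy $c$ of the old game, and visit the sets $A$ of size $m$ in turn. At $A$, replace $c_A(\omega_A)$ by the first symbol that maximizes the average payoff at the $t$ points $\omega^{A,s}$, where all other symbols are supplied by the current strategy.

The current strategy is independent of the points drawn for $A$. Fix $\omega_A$, and compare each symbol's empirical average with its conditional expected payoff. By Hoeffding's maximal inequality, the largest deviation has expectation at most $U\sqrt{2\ln(2|\Sigma|)/t}$. The replacement loses at most twice this amount in expectation. Over at most $R$ replacements, the expected loss is at most $\eps'$.

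The symbols $c_{A'}(\omega^{A,s}_{A'})$ used while visiting $A$ depend on $\omega$ only through $\omega_{A\cap A'}$. They can therefore be stored in the tables of an $(m-1)$-local strategy, and this strategy decodes to the final $c$. Hence the maximum value drops by at most $\eps'$ in expectation, and it never increases.

\emph{Iteration.} After $d$ reductions we have a $0$-local game, whose strategies are single symbols. The list consists of the decodings of all these symbols. The total loss is nonnegative with mean at most $\eps/100$, so Markov's inequality gives (a).

Each reduction has $\log|\Sigma'|\le(1+R^2t)\log|\Sigma|\le O(RU/\eps')^4\log^2|\Sigma|$. So at all levels, $t$ and the logarithm of the alphabet size are at most $(2RU\log|\Sigma|/\eps)^{2^{O(d)}}$, where $\Sigma$ now denotes the original alphabet. Decoding and computing $u'(\omega,\cdot)$ require $u$ only at $\omega$ and at the at most $Rt$ points $\omega^{A,s}$. One value of $u'$ takes at most $1+Rt|\Sigma|$ evaluations of $u$. Multiplying these bounds over the $d$ levels gives (b).
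\end{proof}

\section{Proofs of Theorems~\ref{thm:learn} and~\ref{thm:estimate}}\label{sec:main}

The two algorithms share the following procedure. In it we compute payoffs to within $\eps$ by a fixed rounding rule, which changes every value by at most $\eps$.

\begin{framed}
\noindent{\bf Find-Strategy}

\smallskip
\noindent{\bf Input:} query access to $f$; parameters $n,d,g,\eps$.

\noindent{\bf Output:} a strategy $c$ and a number $v$.
\begin{enumerate}
\item Draw $h:[n]\to[r]$ uniformly, and form the game of Section~\ref{sec:game}. Let $U$ be a moderate bound on its payoff.
\item Construct the list of Lemma~\ref{lem:list}.
\item Draw $O(U^2M_0/\eps^2)$ independent points $\omega$, and compute the average payoff of every listed strategy on these points.
\item Output the strategy $c$ with the largest average, and that average $v$.
\end{enumerate}
\end{framed}

The number $M_0$ is moderate. Each function $u(\omega^\circ,\cdot)$ costs one query, and by Lemma~\ref{lem:list}(b) the same queries serve the whole list. So the procedure makes a moderate number of non-adaptive queries. Its running time is $n$ times the exponential of a moderate quantity.

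By Hoeffding's inequality and a union bound, with probability at least $0.99$ every average is within $\eps$ of the corresponding value. Together with Theorem~\ref{thm:transform} and Lemma~\ref{lem:list}(a), this shows that with probability at least $0.93$,
\begin{equation}\label{eq:final}
|v-\cor(f)|\le O(\eps)\qquad\text{and}\qquad\val(c)\ge\cor(f)-O(\eps).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Output $(1-v)/2$, and rescale $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
Run {\bf Find-Strategy}. To find representatives, let $x^{i+}$ and $x^{i-}$ be $x$ with coordinate $i$ set to $1$ and $-1$, and let $e,e'$ be independent noise vectors. Then
\[
\Inf_i(f_\delta)=\tfrac14\,\E\big[(f(x^{i+}\circ e)-f(x^{i-}\circ e))\,(f(x^{i+}\circ e')-f(x^{i-}\circ e'))\big].
\]
So $O(n\log(2n)D^2/\eps^4)$ queries estimate all influences within $\eps^2/(2D)$, with probability at least $0.99$. In each bucket choose the coordinate with the largest estimate, and run {\bf Extract} on $c$.

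Suppose that the events above all hold. The quantity $\cor(f)-\E[fF]$ is nonnegative because $F\in\cC$. By Theorem~\ref{thm:transform}(ii) and \eqref{eq:final}, its expectation is $O(\eps)$. By Markov's inequality it is $O(\eps)$ with probability at least $0.99$. The overall success probability exceeds $9/10$, and we rescale $\eps$.

{\bf Extract} evaluates $c$ at $n^d$ times a moderate number of points, and each evaluation costs a moderate number of queries. Each sample updates $n^d$ times a moderate number of coefficients in \eqref{eq:explicit}. This gives the stated bounds on queries and time.
\end{proof}

\section{A non-adaptive regularity lemma: Proof of Lemma~\ref{lem:reg}}\label{sec:reg}

\subsection{Previous results and our approach.}

The regularity lemmas of \cite{DSTW14,HKM14} for one polynomial, and that of \cite{DDS14} for $k$ polynomials, produce decision trees. The depth bound in \cite{DDS14} has an exponent that is exponential in $k$. We measure influences against $\|p\|_2^2$, so that their ``regular'' and ``skewed'' leaves become a single case.

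Our proof has two parts. The first shows that a random path meets few influential variables, whatever the order of restriction. It adapts the argument of \cite{DSTW14,HKM14} in which a polynomial becomes skewed with probability $2^{-O(d)}$. The second part is what removes adaptivity. It shows that if many restrictions have some influential variable, then one fixed variable is influential for many restrictions.

\subsection{A random path meets few influential variables.}

Fix distinct variables $i_1,i_2,\dots$, and let $p^{(t)}$ be $p$ with the first $t$ of them restricted at random. Call step $t$ \emph{charged} if $\Inf_{i_t}(p^{(t-1)})>\eta\|p^{(t-1)}\|_2^2$.

\begin{claim}\label{clm:charges}
If $p$ has degree at most $d$ and no zeros on the cube, then the expected number of charged steps is at most $(2d/\eta)^{O(d)}$.
\end{claim}

\begin{proof}
Normalize so that $\|p\|_2=1$, and put $c=\frac9{16}9^{-d}$. By Fact~\ref{fact:hyp} and the Paley--Zygmund inequality, $\Pr[p(x)^2\ge1/4]\ge c$. Let $E$ be the event that $\|p^{(t)}\|_2^2>c/8$ for all $t$. Applying Markov's inequality at the first time this fails gives $\Pr[\neg E\text{ and }p(x)^2\ge1/4]\le c/2$. Hence $\Pr[E]\ge c/2$.

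Let $Z_t=\sum_i\Inf_i(p^{(t)})$, and let $N_t$ count the charged steps up to time $t$. Conditioned on the past, $Z_t$ has mean $Z_{t-1}-\Inf_{i_t}(p^{(t-1)})$. At a charged step this is at most $(1-\eta/d)Z_{t-1}$. Whether step $t$ is charged is determined by the past. So $Z_t(1-\eta/d)^{-N_t}$ is a nonnegative supermartingale, and it starts at a value of at most $d$.

Let $B=1+\lceil(d/\eta)\ln(32d/(\eta c^2))\rceil$. If $E$ holds and a $B$-th charge occurs, then just before that charge the supermartingale is at least $(\eta c/8)e^{\eta(B-1)/d}\ge4d/c$. By the maximal inequality, this has probability at most $c/4$. So with probability at least $c/4$ there are fewer than $B$ charges.

The same reasoning applies to the restricted polynomial after every block of $B$ charges. The expected number of charges is thus at most $B\sum_{m\ge0}(1-c/4)^m=4B/c$.
\end{proof}

\subsection{One variable is influential for many restrictions.}

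\begin{claim}\label{clm:popular}
Let $\deg p\le d$ and $H\subseteq[n]$. For $i\notin H$, let $E_i$ be the set of $\rho\in\bits^H$ with $\Inf_i(p_\rho)>\eta\|p_\rho\|_2^2$. If $\Pr[\bigcup_iE_i]>\eta$, then $\Pr[E_i]\ge(\eta/(2d))^{O(d)}$ for some $i$.
\end{claim}

\begin{proof}
Shrink the sets $E_i$ to make them disjoint while keeping their union. Let $\theta=\max_i\Pr[E_i]$. Choose an integer $L=O(d\log(2d/\eta))$ for which
\[
2e^{-L/8}\le\frac{\eta^3}{2d(L+1)^d}.
\]
Draw $\pi:H\to[L]$ and $s\in\bits^H$ uniformly. For $v\in\bits^L$, define $\rho(v)_i=s_iv_{\pi(i)}$. Let $v,v'$ be independent and uniform, and let $\nu$ be the probability that $\rho(v)$ and $\rho(v')$ lie in the same set $E_i$. We bound $\nu$ from both sides.

Fix $\pi$ and $s$. The restriction $p_{\rho(v)}$ depends on $v$ as a polynomial of degree at most $d$. So these restrictions span a space of dimension at most $(L+1)^d$. Let $(q_l)$ be an orthonormal basis of it. By Cauchy--Schwarz, $\Inf_i(q)\le\|q\|_2^2\sum_l\Inf_i(q_l)$ for every $q$ in the space. Also $\sum_i\sum_l\Inf_i(q_l)\le d(L+1)^d$. Hence the points $\rho(v)$ meet at most $d(L+1)^d/\eta$ of the sets $E_i$.

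Let $\mu$ be the fraction of $v$ with $\rho(v)\in\bigcup_iE_i$. The conditional collision probability is then at least $\mu^2\eta/(d(L+1)^d)$. Since $\E\mu>\eta$, we get $\nu\ge\eta^3/(d(L+1)^d)$.

Now fix $v$ and $v'$ instead, and let $\gamma=\langle v,v'\rangle/L$. The points $\rho(v)$ and $\rho(v')$ are uniform, and their coordinate pairs are independent with correlation $\gamma$. If $|\gamma|\le1/2$, Fact~\ref{fact:hyp} bounds the collision probability by
\[
\sum_i\sum_S|\gamma|^{|S|}\,\widehat{\mathbf 1_{E_i}}(S)^2\le\sum_i\Pr[E_i]^{4/3}\le\theta^{1/3}.
\]
The event $|\gamma|>1/2$ has probability at most $2e^{-L/8}$. Thus $\nu\le\theta^{1/3}+2e^{-L/8}$. Combining the two bounds gives $\theta^{1/3}\ge\eta^3/(2d(L+1)^d)$, as required.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:reg}.}

Start with $H=\emptyset$. While the conclusion of the lemma fails for some $j$, add to $H$ the variable that Claim~\ref{clm:popular} provides for $p_j$. The process ends, since the conclusion holds for $H=[n]$.

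It produces a deterministic sequence of variables. Each step of this sequence is charged for some $p_j$ with probability at least $(\eta/(2d))^{O(d)}$. By Claim~\ref{clm:charges}, the expected number of charges over all $k$ polynomials is at most $k(2d/\eta)^{O(d)}$. Hence the sequence has length at most $k(2d/\eta)^{O(d)}$. \qed

\end{document}
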